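\documentclass[fleqn,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medskip\par}
\newcommand{\head}[1]{\medskip\noindent\underline{#1}\\}

\title{Finite time blow-up for the two-dimensional Broadwell model.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}\\
A bounded, non-negative, compactly supported initial value is constructed for which the solution of the time-dependent two-dimensional Broadwell model becomes unbounded in finite time. The singularity is the end point of a cascade of head-on collisions, each of which compresses the packets needed for the next one. Particles escaping a collision are recovered at coarser scales, and the strength of each packet is fixed by a causal choice of the initial value.
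\footnotetext[1]{2020 Mathematics Subject Classification 82C40, 35B44, 35L60.}
\footnotetext[2]{Key words; Broadwell model, discrete velocity Boltzmann equation, blow-up.}

\section{Introduction.}
The Cauchy problem for the Broadwell model in the plane is
\begin{align}
&(\partial_t+\partial_x)F_1=(\partial_t-\partial_x)F_2=F_3F_4-F_1F_2,\nonumber\\
&(\partial_t+\partial_y)F_3=(\partial_t-\partial_y)F_4=F_1F_2-F_3F_4,\qquad F(0,\cdot)=f^0.\label{broadwell}
\end{align}
Here $F_i(t,x,y)\geq0$ is the density of particles with velocity $v_i$, where $v_1=-v_2=(1,0)$ and $v_3=-v_4=(0,1)$. Solutions are taken in mild form,
\begin{align*}
F_1(t,x,y)=f^0_1(x-t,y)+\int_0^t(F_3F_4-F_1F_2)(s,x-t+s,y)\,ds,
\end{align*}
and likewise for $F_2,F_3,F_4$. For a bounded non-negative Borel function $f^0$, iteration gives a unique non-negative solution on a maximal interval $[0,t_*[$, bounded on every shorter interval. The question is whether $t_*$ can be finite.

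\begin{theorem}\label{main}
There is a bounded, non-negative, compactly supported $f^0$ for which $t_*<\infty$. The solution stays bounded outside every neighbourhood of $(x,y)=0$, and for some $c>0$,
\begin{align*}
\|F(t)\|_{L^\infty(\R^2)}\geq c\,(t_*-t)^{-8/5},\qquad 0\leq t<t_*.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] The initial value can be taken with arbitrarily small mass, entropy $\int\sum_i f^0_i|\ln f^0_i|$ and $L^p$ norm, for any given $p<2$.
\item[(b)] There are non-negative $C^\infty$ initial values, uniformly bounded and supported in one disc, whose solutions exceed any given bound before one fixed time.
\item[(c)] For the stationary four-velocity model in $\R^3$ with velocities $(1,v_i)$, there are a box and bounded ingoing boundary values admitting no bounded solution.
\end{itemize}
\end{corollary}

In one space dimension, bounded data give global solutions \cite{T}, \cite{Be}, \cite{Bo1}; see the survey \cite{IP}. In several dimensions this is known for small data \cite{Bo2}, and recent global results for \eqref{broadwell} in a rectangle also assume smallness \cite{SA}. Solutions becoming unbounded as $t\to\infty$ are given in \cite{I}. The stationary problem in the plane is solvable for large data. Continuous solutions of the Broadwell model in a rectangle were obtained in \cite{CIS} and renormalized ones in \cite{AN1}, and a generic class of plane models is treated in \cite{AN2}. Corollary \ref{cor}(c) shows that the existence of bounded solutions does not carry over to general models in three dimensions.

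The work closest to the present one is that of Bressan and Fonte \cite{BF}. They exclude self-similar blow-up for \eqref{broadwell}, and show that blow-up must be faster than $(t_*-t)^{-1}$ by at least a factor of order $\ln|\ln(t_*-t)|$. They point out that mass is conserved on certain planes in space-time, and must concentrate there if blow-up is to occur. They also sketch a scenario in which old packets of particles keep younger ones inside the backward cone, and leave its realization open. That picture is the starting point here.

The initial value in Theorem \ref{main} is discontinuous, and the proof uses this. Blow-up from continuous data, the setting of \cite{BF}, is not settled beyond Corollary \ref{cor}(b). Nothing is claimed about continuation past $t_*$ as a renormalized solution.

Informally, the mechanism is as follows. Let a thin layer of planes, each carrying mass $m$, meet a much heavier packet head-on. The heavy packet acts as a mirror, and the deflected particles leave with about $m$ times its density. For large $m$ they can serve as a denser mirror in the next round. A fixed fraction of the particles passes through any such mirror, so that this cycle alone would die out. We therefore run a growing number of cycles side by side, at different scales. A particle missed by one cycle is picked up by the next coarser one, and is lost only if all of them miss it.

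The paper is organized as follows. Section \ref{geometry} fixes the positions of all packets and shows that they meet only as intended. Section \ref{collision} estimates a single collision. The masses are chosen in Section \ref{initial}, where the collisions are assembled into a solution.

\section{Geometry of the packets.}\label{geometry}
The construction depends on a large parameter $\lambda$, which is chosen last. The constants $C$ and the terms $O(\cdot)$, $o(\cdot)$ refer to $\lambda\to\infty$, and are uniform in all indices. Time is shifted so that blow-up occurs at $t=0$. Lemma \ref{strips} describes the intervals of planes that carry mass, and Lemma \ref{tracks} determines which packets travel on a common line.

\head{Charts.}
Put
\begin{align*}
p_0=\tfrac12(t-x-y),\quad p_1=\tfrac12(t-x+y),\quad p_2=\tfrac12(t+x+y),\quad p_3=\tfrac12(t+x-y),
\end{align*}
with indices modulo $4$. The level sets of $p_i$ are the planes of \emph{family} $i$. Each characteristic is the intersection of two planes of adjacent families, and along it the other two $p_i$ increase at unit speed. Let $s_n(i)=1-i$ for even $n$, and $s_n(i)=3-i$ for odd $n$. The \emph{chart} $(n,i)$ of \emph{round} $n$ is
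\begin{align*}
(a,b,c,d)=(p_i,\ p_{i+2},\ p_{s_n(i)},\ p_{s_{n+1}(i)}),\qquad a+b=c+d=t.
\end{align*}
In this chart $u,w,g,h$ denote the densities travelling on the lines where $(a,c)$, $(b,d)$, $(a,d)$, $(b,c)$, respectively, are constant. Then \eqref{broadwell} reads
\begin{align}\label{system}
D_uu=D_ww=gh-uw,\qquad D_gg=D_hh=uw-gh,
\end{align}
with derivatives along these lines. The \emph{track} of a $u$- or $w$-line is the constant $c-a=b-d$. The track of a $g$- or $h$-line is $d-a=b-c$. The $g$-lines of chart $(n,i)$ are the $u$-lines of chart $(n+1,i)$. They are also the $w$-lines of the chart of round $n+1$ in which $d=p_i$. The track is the same in all three descriptions.

\head{Stages.}
Define \emph{depths} by
\begin{align*}
j(n,0)=\tfrac{41}2+2n,\qquad j(n,\nu)=j(n,\nu-1)-\min(n-100\nu,40)\quad(\nu\geq1,\ n\geq100\nu).
\end{align*}
A \emph{stage} is a pair $\sigma=(n,\nu)$ with $n\leq200(\nu+1)$, and with $n>100\nu$ if $\nu\geq1$. It has round $n$ and \emph{lane} $\nu$. Negative rounds occur only as notation. The predecessor of $\sigma$ is $\pi\sigma=(n-1,\nu)$, except that $\pi(100\nu+1,\nu)=(100\nu,\nu-1)$ for $\nu\geq1$. Write $\rho\preceq\sigma$ if $\rho=\pi^l\sigma$ for some $l\geq0$. The stage is \emph{mature} if $\nu\geq1$ and $n\geq100\nu+15$.

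Within a round, depth decreases strictly with the lane. Moreover
\begin{align}\label{depths}
j(\sigma)-j(\pi\sigma)\in\{1,2\},\qquad j(\sigma)\geq20+\tfrac85n\quad(n\geq0).
\end{align}
A stage has at most two successors, of which at most one is mature. If $(n,\nu)$ is mature, then in each of the rounds $n$, $n-1$, $n-2$, all lanes $\nu'<\nu$ are deeper than lane $\nu$ by at least $13$. Finally, put $k(\sigma)=j(\sigma)-\frac{39}4$.

\head{Words and keys.}
Let $e_n^i=\lambda^{-n}+\frac14(-1)^i\lambda^{-n-1}$. In a chart, a superscript $b$, $c$ or $d$ stands for the family of that coordinate. For each chart of round $n$, define a space-time vector $\omega=\omega_n^d$ by
\begin{align}\label{omega}
d(\omega)=-e_n^d,\qquad(b-d)(\omega)=e_{n-1}^b-e_{n-1}^c=\pm\tfrac12\lambda^{-n},\qquad a(\omega)=-3\lambda^{-n}.
\end{align}
A \emph{word} of family $i$ is a finite set $z$ of non-negative integers, its letters. It determines the point
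\begin{align*}
X_i(z)=\omega_n^i+X_{s_{n+1}(i)}(z\setminus\{n\}),\quad n=\min z,\qquad X_i(\emptyset)=0.
\end{align*}
We write $a(z)$ for $a(X_i(z))$, and so on. An \emph{offset} is a formal finite sum $\xi=\sum\xi_k\lambda^{-k}$, with $k\in\Z+\frac34$ and $\xi_k\in\Z$. A \emph{key} is a pair $q=(z,\xi)$. The letters of $z$ and the indices $k$ are called \emph{levels}. For a stage $\rho$, the notations $z|\rho$, $\xi|\rho$, $q|\rho$ mean that only levels below $j(\rho)$ are kept.

All positions below are sums of terms $O(\lambda^{-k})$ indexed by levels, and two positions are compared at the first level where they disagree. If words of one family agree below the integer $k$, then their contributions at level $k$ take only two values, $0$ and one vector $\omega$. By \eqref{omega}, for $x,x',x''\in\{0,\omega\}$ and adjacent coordinates $p,p'$,
\begin{align}\label{sidon}
|p(x')-p(x)-p'(x'')+p'(x)|\geq\tfrac13\lambda^{-k}\quad\text{unless }x=x'=x''.
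\end{align}
In particular, $p(\omega)$ and $(p-p')(\omega)$ are of exact order $\lambda^{-k}$. Levels and depths are at least $\frac14$ apart. So, if two positions differ by $O(\lambda^{-j})$ for a depth $j$, no non-zero term of the form \eqref{sidon} and no non-zero integer coefficient can occur first in their difference at a level below $j$.

Let $B_\iota=0$ for $\iota\geq10$, and define downwards
\begin{align*}
G_\iota=4B_{\iota+1}+4,\qquad B_\iota=(G_\iota+2)B_{\iota+1}+1\quad(\iota\leq9).
\end{align*}
The operator $\Gamma_\sigma$ multiplies the coefficient $\xi_k$ of an offset by $G_{\lceil j(\pi\sigma)-k\rceil}$ if $k<j(\pi\sigma)$, and deletes the other coefficients.

\head{Strips.}
A \emph{strip} is an interval of planes in one family. It has a stage, a key, a centre, and a second key called its \emph{aim}. The aim will be the address of the planes that the strip deflects. Let $\sigma$ be a stage of round $n$, let $\rho=\pi\sigma$, and work in a chart $(n,i)$.

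For a key $q=(z,\eta)$ of family $i$ with letters larger than $n$, the strip $S(q,\sigma)$ has the family of $d$, stage $\sigma$, aim $q|\rho$, and
\begin{align*}
\text{word }\{n\}\cup(z|\rho),\qquad\text{offset }\xi=\lambda^{-k(\sigma)}+\Gamma_\sigma\eta,\qquad\text{centre }-e_n^d+d(z|\rho)+\xi.
\end{align*}
It is of \emph{type T} if $\eta|\rho=0$, and of \emph{type R} otherwise. For $q=q|\rho$, define the tracks
\begin{align}
&\ell(q,\rho)=-e_{n-1}^c+c(z|\pi\rho)-a(z)+\lambda^{-k(\rho)}+\Gamma_\rho\eta-\eta,\label{ell}\\
&\ell_0(z)=-e_{n-1}^c+(c-a)(z).\nonumber
\end{align}
Thus $\ell(q,\rho)$ is the centre of $S(q,\rho)$ minus $a(z)+\eta$.

Let $\delta$ be a strip of any type, with the family of $d$, stage $\sigma$, offset $\xi$ and aim $q=(z,\eta)$. The strip $P(\delta)$, of \emph{type P}, has the family of $b$, stage $\rho$, aim $(\key\delta)|\pi\rho$, and
\begin{align}
&\text{word }\{n-1,n\}\cup z,\qquad\text{offset }\lambda^{-k(\rho)}+\Gamma_\rho\eta-\eta+\xi|\rho,\label{P}\\
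&\text{centre }-e_n^d+d(z)+\xi|\rho+\ell(q,\rho).\nonumber
\end{align}
If $\delta$ is of type T and $\sigma$ is mature, there is also a strip $K(\delta)$, of \emph{type K}. It is defined in the same way, but with offset $\xi=\lambda^{-k(\sigma)}$, and with $\ell_0(z)$ instead of $\ell(q,\rho)$ in the centre.

From now on, strips are the members of the smallest collection with the following two properties.
\begin{itemize}
\item It contains $S((z,0),\sigma)$ for every stage $\sigma$ of round $n\geq0$, every family, and every word $z$ whose letters are all at least $n+3$.
\item With a strip $\alpha$ of stage $\sigma_\alpha$ and round at least $1$, it contains $P(\alpha)$, $K(\alpha)$ when defined, and $S(\key\alpha,\rho)$ for all $\rho\preceq\pi^2\sigma_\alpha$ of non-negative round.
\end{itemize}
Let $J_\alpha$ be the closed interval around the centre of $\alpha$, of length $\lambda^{-j(\sigma_\alpha)}$ for the types R, P, K, and of one tenth of that length for type T. Strips of the types R, P, K are called \emph{thin}. A \emph{client} of a strip $\delta$ of stage $\sigma$ is a strip $\alpha$, of the family of the aim of $\delta$, such that $(\key\alpha)|\pi\sigma$ is that aim.

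Strips of type T will be opaque mirrors which carry particles from round to round. Strips of type R take a given strip out of this stream and spread it evenly. Those of type P and K put it on the track where it is to act.

The following facts are read off the definitions, by induction over the construction. The lowest level $k_\alpha$ in the offset of $\alpha$ has coefficient $1$. It is $k(\sigma_\alpha)$, except that $k_{K(\delta)}=k_\delta$. Hence
\begin{align}\label{lead}
j(\sigma_\alpha)-\tfrac{39}4\leq k_\alpha\leq j(\sigma_\alpha)-\tfrac{31}4<j(\pi^3\sigma_\alpha).
\end{align}
In particular $S(\key\alpha,\pi^2\sigma_\alpha)$ is of type R, so all strips of type T are among those listed first. The types P and K are exactly those whose word begins with two consecutive integers. Next, the coefficient at level $k$ of a strip of stage $\sigma$ has modulus at most $B_{\lceil j(\pi\sigma)-k\rceil}$. Consequently the multiplier $G$ of $\Gamma_\sigma$ at level $k$ satisfies
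\begin{align}\label{G}
G\geq4|\xi_k|+4\quad\text{for the offset $\xi$ of any strip $\alpha$ with }j(\pi\sigma_\alpha)>j(\pi\sigma).
\end{align}
Finally, by \eqref{omega}, the centre of a strip $\alpha$ of family $i$ with key $(z,\xi)$ agrees with $p_i(z)+\xi$ at all levels below $j(\pi\sigma_\alpha)$.

\begin{lemma}\label{strips}
Let $\alpha,\alpha'$ be strips of the same family.
\begin{itemize}
\item[(a)] If $k_\alpha=k_{\alpha'}$ and their words agree below this level, then they have the same stage $\sigma$, and both or neither are of type K. In that case, for $k_\alpha<j\leq j(\pi\sigma)$, their keys agree below $j$ if and only if their aims do.
\item[(b)] If $\alpha\neq\alpha'$, then $J_\alpha\cap J_{\alpha'}=\emptyset$. The interval $J_\alpha$ lies to the left of $J_{\alpha'}$ if $\alpha$ has an earlier round, or if $k_{\alpha'}<k_\alpha$ and the words agree below $k_{\alpha'}$.
\item[(c)] Let $\alpha$ be a client of a strip $\delta$ of stage $\sigma$. Then $\pi\sigma_\alpha=\sigma$ if $\delta$ is of type P or K, $\sigma\preceq\pi^2\sigma_\alpha$ if it is of type R, and $j(\pi\sigma_\alpha)>j(\sigma)+3$ if it is of type T. Summing over all clients,
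\begin{align}\label{load}
\sum_\alpha\lambda^{-j(\pi\sigma_\alpha)}\leq
\begin{cases}C\lambda^{-j(\sigma)-1}&\text{for the types T, R},\\ C\lambda^{-j(\sigma)}&\text{for the types P, K}.\end{cases}
\end{align}
\end{itemize}
\end{lemma}
\underline{Proof of Lemma \ref{strips}.}\\
(a) The first letter is the round $n$, and it lies below $k_\alpha$. Stages of one round have distinct depths, and a mature stage of round $n+1$ has a depth different from all depths of round $n$. This gives the first assertion.

The word of the aim is the word of the strip without its first letter, truncated. For the types T and R, the offset and the offset of the aim determine each other level by level. For $\alpha=P(\delta)$, the coefficient in \eqref{P} at a level $k_\alpha<k<j$ is $(G-1)\eta_k+\xi_k$. By \eqref{G} it determines $\xi_k$, which is the coefficient of the aim of $\alpha$. Conversely, the aim of $\alpha$ below $j$ determines $\eta$ below $j$. This follows from what has just been proved, applied to $\delta$, if $k_\delta<j$; otherwise $\eta$ vanishes below $j$. Type K is immediate.

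(b) A strip of round $n$ lies at $-\lambda^{-n}(1+o(1))$. If the words differ below both leading levels, or if the leading levels differ, comparison by levels gives the assertions. Otherwise the stages coincide. Then different keys give centres differing at a level below $j(\sigma)$, by \eqref{sidon}. Equal keys give equal strips, by (a).

(c) The aim of a thin strip is the truncated key of a strip having the stated property, and by \eqref{lead} the truncation keeps the leading level. So (a) applies. For type T we have $k_\alpha>j(\pi\sigma)$, and \eqref{lead} gives the inequality.

The offsets of a given stage range over a set of bounded cardinality. So there is an absolute constant $N$ bounding the number of strips of a given family and stage $\sigma$ whose words agree below $j(\sigma)-10$. A thin strip therefore has at most $N$ clients. A strip of type T has at most $C2^l$ clients of depth $j(\sigma)+l$. This proves \eqref{load}. \cqfd

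Fix a chart $(n,i)$ with $n\geq1$. A \emph{test pair} $(\alpha,\gamma)$ consists of a strip $\gamma$ of type T or R, of round $n-1$ and of the family of $c$, and a client $\alpha$ of $\gamma$. Its lines are the $u$-lines with $(a,c)\in J_\alpha\times J_\gamma$. If $\gamma$ has stage $\rho$, their tracks lie within $\frac12|J_\gamma|+o(\lambda^{-j(\rho)})$ of $\ell((\key\alpha)|\rho,\rho)$.

A \emph{mirror pair} $(\delta,\beta)$ consists of a strip $\beta$ of type P or K, of round $n-1$ and of the family of $b$, and a client $\delta$ of $\beta$. Its lines are the $w$-lines with $(b,d)\in J_\beta\times J_\delta$. It is \emph{proper} if $\beta=P(\delta)$ or $\beta=K(\delta)$. All tracks of test pairs and mirror pairs lie within $O(\lambda^{-n-1})$ of $-e_{n-1}^c$.

In the next lemma, the key $q$ in an expression $\ell(q,\rho)$ either has offset zero, or is $(\key\alpha)|\rho$ with $j(\pi\sigma_\alpha)>j(\rho)$. By Lemma \ref{strips}(c), this covers test pairs and all aims. Two tracks are called \emph{close} if they differ by at most $2\lambda^{-j}$, where $j$ is the smaller depth of the two stages of round $n-1$ involved.

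\begin{lemma}\label{tracks}
Let $(\delta,\beta)$ be a mirror pair, with $\beta$ of stage $\rho$.
\begin{itemize}
\item[(a)] If $\ell(q_1,\rho_1)$ and $\ell(q_2,\rho_2)$ are close, then $\rho_1=\rho_2$ and $q_1|\pi\rho_1=q_2|\pi\rho_1$.
\item[(b)] If a track of $(\delta,\beta)$ is close to $\ell(q,\rho_1)$, then the pair is proper and the aim of $\delta$ is $q|\rho$. Moreover $\rho_1=\rho$ if $\beta$ is of type P, and $k(\rho_1)>j(\rho)$ if it is of type K.
\item[(c)] Let $\delta_1$ have aim $(z,0)$, let $K(\delta_1)$ be defined, with stage $\rho_1$, and let a track of $(\delta,\beta)$ be close to $\ell_0(z)$. If $j(\rho)\leq j(\rho_1)$, then $\beta=K(\delta)$ and $\delta$ has aim $(z|\rho,0)$. Otherwise $J_\delta$ lies to the left of $J_{\delta_1}$.
\item[(d)] Let $n\geq2$, and let two mirror pairs $(\delta_1,\beta_1)$, $(\delta_2,\beta_2)$ have a common track. Put $\gamma_l=S(\key\delta_l,\pi^2\sigma_{\delta_l})$. Then either $\beta_1$ and $\beta_2$ have the same stage, type and aim, or, after exchanging the indices if necessary, $J_{\delta_1}$ lies to the left of $J_{\delta_2}$ and $J_{\gamma_1}$ lies to the left of $J_{\gamma_2}$.
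\end{itemize}
\end{lemma}
\underline{Proof of Lemma \ref{tracks}.}\\
(a) In \eqref{ell} the first non-zero offset coefficient is a $1$ at level $k(\rho)$. The other terms below $j(\pi\rho)$ are $(c-a)(x)$ at integer levels and $(G-1)\eta_k$ at the others, where $x$ is the contribution of the word. They determine $q|\pi\rho$. This proves (a). For later use, note that between $j(\pi\rho)$ and $j(\rho)$ the terms are $-a(x)$ and $-\eta_k$.

Now write $\beta=P(\delta')$ or $K(\delta')$. By Lemma \ref{strips}(a), $\delta$ and $\delta'$ have the same stage $\sigma$, and their keys and aims agree below $j(\pi\rho)$. Denote their aims by $q^0=(z^0,\eta^0)$, $q'=(z',\eta')$, and their offsets by $\xi^0,\xi'$. The tracks of the pair lie within $\lambda^{-j(\rho)}$ of
\begin{align*}
L=\ell(q',\rho)+d(z')-d(z^0)+(\xi'-\xi^0)|\rho,
\end{align*}
where $\ell(q',\rho)$ is replaced by $\ell_0(z')$ for type K. Below $j(\pi\rho)$, $L$ agrees with $\ell(q^0,\rho)$ for type P, and with $\ell_0(z^0)$ for type K.

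(b) Write $q=(z,\eta)$, and let $\beta$ be of type P. As in (a), $\rho_1=\rho$, and $q,q^0,q'$ agree below $j(\pi\rho)$. At an integer level between $j(\pi\rho)$ and $j(\rho)$, equality of $L$ and $\ell(q,\rho)$ means $a(x')-a(x)=d(x')-d(x^0)$. By \eqref{sidon}, $x=x'=x^0$. At a non-integer level $k$ it means
\begin{align*}
\eta_k'-\eta_k=\xi_k'-\xi_k^0.
\end{align*}
Let $G$ be the multiplier of $\Gamma_\sigma$ at this level. If $\delta,\delta'$ are of type T or R, the right-hand side is $G(\eta_k'-\eta_k^0)$. If they are of type P or K, it is $\eta_k'-\eta_k^0$ plus a multiple of $G-1$, by \eqref{P}. In both cases \eqref{G} gives $\eta_k=\eta_k^0$. Thus $q=q^0$, and $L$ agrees with $\ell(q^0,\rho)$ at all levels. So $\beta$ has the key of $P(\delta)$, and equals $P(\delta)$.

Let $\beta$ be of type K. Then $\delta$ is of type T or R, and the offset part of $L$ is $-\Gamma_\sigma\eta^0$. None of its coefficients equals $1$, so $k(\rho_1)>j(\rho)$. Hence $\ell(q,\rho_1)$ agrees with $\ell_0(z)$ below $j(\rho)$, and $\eta|\rho=0$. Comparison gives $\eta^0=0$, and $b(x')-d(x^0)=(b-d)(x)$ at integer levels. By \eqref{sidon}, $z'=z^0=z|\rho$. So $\delta=\delta'$.

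(c) Let $j(\rho)\leq j(\rho_1)$. Type P is excluded by its coefficient at level $k(\rho)$, and for type K the last comparison applies. Let $j(\rho)>j(\rho_1)$. Since $\delta_1$ has a mature stage, the lane of $\delta$ is deeper by at least $13$. Then the words of $\delta$ and $\delta_1$ agree below $j(\rho_1)$, and $k_\delta>k_{\delta_1}$. Apply Lemma \ref{strips}(b).

(d) Let $\rho_l$ be the stage of $\beta_l$, with $j(\rho_1)\geq j(\rho_2)$. Comparison of the tracks shows that the words of $\delta_1,\delta_2$ agree below $j(\pi\rho_2)$.

If $\beta_2$ is of type P, its coefficient at level $k(\rho_2)$ forces $\beta_1$ to be of type P with $\rho_1=\rho_2$. Then the aims of $\delta_1,\delta_2$ agree below $j(\pi\rho_2)$. If $k_{\delta_1}=k_{\delta_2}$, so do their keys, by Lemma \ref{strips}(a), and the first alternative holds. Otherwise the strip with the larger leading level lies to the left. The strips $\gamma_1,\gamma_2$ have the same stage and word, and are ordered in the same way, by \eqref{lead} and the positivity of the multipliers.

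If $\beta_2$ is of type K and $\rho_1=\rho_2$, then $\beta_1$ is of type K too. Both $\delta_l$ belong to the mature successor of $\rho_2$, and the first alternative holds. If $\beta_2$ is of type K and $\rho_1\neq\rho_2$, the lane of $\delta_1$ is deeper by at least $13$. Then $k_{\delta_1}>k_{\delta_2}$ and $k_{\gamma_1}>k_{\gamma_2}$, and Lemma \ref{strips}(b) gives the second alternative. \cqfd

\section{A single collision.}\label{collision}
This section treats one chart $(n,i)$, $n\geq1$, in four lemmas. Lemma \ref{region} locates the collisions. Lemma \ref{bounds} shows that the solution is bounded and that the mirrors are hardly affected. Lemmas \ref{relay} and \ref{place} describe the packets leaving thin strips.

The constants are fixed in the following order. First $\epsilon=2^{-205}$, $\Theta=\ln(2/\epsilon)$ and $A=20e^\Theta$. Then $E>0$ is a small absolute constant, and $\kappa=E^2/N$. Then $M$ is given by \eqref{M} below, and finally $\lambda$ is taken large. Constants implied in $O(E)$ and $O(E^2)$ are absolute. For a strip $\alpha$, put
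\begin{align*}
r_\alpha=\lambda^{j(\sigma_\alpha)-j(\pi\sigma_\alpha)}\leq\lambda^2.
\end{align*}

The \emph{collision} $(n,i)$ is the solution of \eqref{system} in $\R^3$ which for early times equals $u=u^{in}(a,c)$, $w=w^{in}(b,d)$, $g=h=0$. Its value of $g$ for late times is denoted by $g^{out}(a,d)$. The inflows are non-negative Borel functions, subject to two hypotheses.
\begin{itemize}
\item[(H1)] $u^{in}$ is carried by test pairs. On a pair $(\alpha,\gamma)$, $u^{in}\leq4AMr_\alpha\lambda^{j(\sigma_\gamma)}$. For $a\in J_\alpha$, $\int u^{in}dc\leq Mr_\alpha$.
\item[(H2)] $w^{in}$ is carried by mirror pairs. Let $\delta$ have stage $\sigma$ and aim $q=(z,\eta)$, and put $\rho=\pi\sigma$. Then $w^{in}\leq3A\lambda^{j(\sigma)}$ for $d\in J_\delta$. If $\delta$ is thin, then on $J_{P(\delta)}\times J_\delta$
\begin{align*}
w^{in}=\kappa\lambda^{j(\sigma)}(1+e(b,d)),\qquad|e|\leq E,\qquad\int_{J_{P(\delta)}}e(b,d)\,db=0.
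\end{align*}
If $\delta$ is of type T, then $\int_{J_\delta}w^{in}(\ell+d,d)\,dd\geq\Theta$ for every $\ell$ within $\frac13\lambda^{-j(\rho)}$ of $\ell(q,\rho)$. The same holds around $\ell_0(z)$ if $K(\delta)$ is defined.
\end{itemize}

With this notation, the \emph{first window} of $\delta$ is the set of $(c,b)\in J_{S(q,\rho)}\times J_{P(\delta)}$. If $K(\delta)$ is defined, $\delta$ also has a \emph{second window} $J^0\times J_{K(\delta)}$, where $J^0$ has centre $-e_{n-1}^c+c(z)$ and length $\frac1{10}\lambda^{-j(\rho)}$. Let $\cR$ be the set of points such that, for some strip $\delta$ of round $n$ and some client $\alpha$ of $\delta$,
\begin{align*}
d\in J_\delta,\qquad a\in J_\alpha,\qquad(c,b)\text{ lies in a window of }\delta.
\end{align*}
Such a point is said to belong to $(\alpha,\delta)$. Note that $(\alpha,\delta)$ is a test pair or a mirror pair of round $n+1$.

\begin{lemma}\label{region}
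Consider the lines of all test pairs and mirror pairs, and all forward half-lines issued from $\cR$. Among these, a $u$-line meets a $w$-line only in $\cR$, and a $g$-line meets an $h$-line only in $\cR$. Suppose that a $g$-line issued from $(\alpha,\delta)$ meets an $h$-line issued from $(\alpha_1,\delta_1)$. Then $\delta_1=\delta$ if $\delta$ is of type T or R. Otherwise $\delta_1$ has the same stage, type and aim as $\delta$.
\end{lemma}
\underline{Proof of Lemma \ref{region}.}\\
A $w$-line issued from $\cR$ belongs to a mirror pair, and a $u$-line issued from a first window belongs to a test pair. Let a line of a test pair $(\alpha,\gamma)$ meet a line of a mirror pair $(\delta,\beta)$. By Lemma \ref{tracks}(b), the pair is proper and $\alpha$ is a client of $\delta$. If $\beta$ is of type P, the point is in the first window. If it is of type K, then $J_\gamma$ lies within $o(\lambda^{-j(\rho)})$ of the centre of $J^0$, and the point is in the second window.

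For a $u$-line issued from the second window of a strip $\delta_1$, use Lemma \ref{tracks}(c). Its second alternative is impossible, since $d$ increases along the half-line. The first one places the point in the second window of $\delta$.

Now let a $g$-line and an $h$-line meet. Then $(\alpha,\delta)$ and $(\alpha_1,\delta_1)$ have a common track, as pairs of round $n+1$. By \eqref{omega}, the tracks of test pairs and of mirror pairs coming from the present chart are about $\frac12\lambda^{-n-1}$ apart. So both pairs are of the same sort. For test pairs, $\delta_1=\delta$ by Lemma \ref{tracks}(a).

For mirror pairs, apply Lemma \ref{tracks}(d), whose strips $\gamma_l$ are now the $c$-intervals of the windows. The coordinate $c$ increases along the $g$-line and is constant on the $h$-line, and the reverse holds for $a$. Thus the $h$-line starts at a smaller $a$ and a larger $c$ than the $g$-line. This rules out the second alternative. In the first, $\delta$ and $\delta_1$ have the same key below $j(\pi\sigma_\delta)$, by Lemma \ref{strips}(a), and therefore the same window. In all cases the meeting point belongs to $(\alpha,\delta)$. \cqfd

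\begin{lemma}\label{bounds}
Under (H1) and (H2), the collision exists and is bounded, with a bound depending only on $n$ and the constants. Outside $\cR$, $uw=gh=0$. For $d\in J_\delta$ and $j=j(\sigma_\delta)$,
\begin{align}\label{wbound}
(1-o(1))w^{in}\leq w\leq w^{in}+o(\lambda^j).
\end{align}
If $\delta$ is of type T or R, then $\int h\,dc=o(1)$ along every $g$-half-line issued from $(\alpha,\delta)$. The part of $g^{out}$ carried by test pairs satisfies (H1) for the chart $(n+1,i)$.
\end{lemma}
\underline{Proof of Lemma \ref{bounds}.}\\
Solve \eqref{system} with the right-hand sides multiplied by the indicator function of $\cR$. The solution is carried by the lines of Lemma \ref{region}. So $uw$ and $gh$ vanish outside $\cR$, and it solves \eqref{system} itself.

\head{Step I. Upper bounds.}
By (H1), \eqref{load} and Lemma \ref{tracks}(a),
\begin{align}\label{thin}
\int u^{in}\,da\leq C\lambda^{-1},\quad\text{both at fixed $c$ and at fixed track.}
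\end{align}
The conservation laws $D_uu+D_gg=0$ and $D_uu+D_hh=0$ hold on the planes $a=\text{const}$ and $c=\text{const}$, respectively. They show that the integral of $u$ is at most $Mr_\alpha$ along a $g$-line with $a\in J_\alpha$, and at most $C\lambda^{-1}$ along an $h$-line.

Let $Y(t)$ be the supremum of $w\lambda^{-j(\sigma_\delta)}$ over $d\in J_\delta$, all $\delta$, and times up to $t$. The points of $\cR$ on one $h$-line involve only clients of one strip of type P or K, and these have the same stage. Hence, at points belonging to $(\alpha,\delta)$,
\begin{align}\label{gh}
g\leq YMr_\alpha\lambda^j,\qquad h\leq CY\lambda^{j-1}.
\end{align}
By \eqref{load}, $\int g\,da\leq CY$ along a $w$-line. Therefore $w\leq w^{in}+CY^2\lambda^{j-1}$, and $Y\leq3A+CY^2/\lambda$. Since $Y$ is continuous and initially at most $3A$, it stays below $4A$. This proves the upper bound in \eqref{wbound}. It also bounds $g$ and $h$, and then $u$, because round $n$ has finitely many strips. So the solution exists for all times, and $g^{out}$ has the bounds required in (H1).

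If $\delta$ is of type T or R, all the $h$ met by a $g$-half-line is created in $\delta$, on the same track. Its integral is at most
\begin{align*}
\iint uw\,da\,dc\leq4A\lambda^j\sum_\alpha|J_\alpha|Mr_\alpha\leq C\lambda^{-1}.
\end{align*}

\head{Step II. The lower bound.}
Fix a track, and let $U(d)$ be the integral of $u$ along the $w$-line with this track and this value of $d$. Then $w\geq w^{in}e^{-U(d)}$, and initially $U\leq C\lambda^{-1}$ by \eqref{thin}. The function $U$ can increase only in a strip $\delta$ where the track meets $\cR$. By \eqref{gh}, the gain in one strip is at most $\iint gh\,da\,dd\leq C\lambda^{-1}$.

By Lemma \ref{tracks}(a), the track meets first windows of at most $2N$ strips. If it meets the second window of $\delta$, then (H2) applies to it. As long as $U\leq1$, the particles entering $\delta$ then survive with a factor at most $e^{-\Theta/e}\leq\frac12$. Passing through the strips in the order of increasing $d$, we find $U\leq C\lambda^{-1}$ throughout. \cqfd

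\begin{lemma}\label{relay}
Let $\alpha$ be a client of a strip $\delta$ of type R and stage $\sigma$, and let $\gamma=S(\key\alpha,\pi\sigma)$. For $a\in J_\alpha$, put $m(a)=\int_{J_\gamma}u^{in}dc$. If $\gamma$ is of type R, assume that $u^{in}\leq2m(a)/|J_\gamma|$ on $J_\gamma$. Then
\begin{align*}
g^{out}(a,d)=m(a)\,\kappa\lambda^{j(\sigma)}(1+O(E)),\qquad d\in J_\delta.
\end{align*}
\end{lemma}
\underline{Proof of Lemma \ref{relay}.}\\
The other strips of round $n$ having $\alpha$ as a client are of type T. The depth of their predecessors is below $k_\alpha<j(\pi\sigma)$, so they lie to the right of $\delta$, by Lemma \ref{strips}(b). Thus the particles on the plane $a$ reach $\delta$ unperturbed. There, at most a fraction $2\kappa$ of them collide, so $u$ differs from $u^{in}$ by at most $4\kappa m(a)$ in $L^1(J_\gamma)$.

For fixed $a$ and $d$, the condition $b\in J_{P(\delta)}$ describes a $c$-interval of length $\lambda^{-j(\pi\sigma)}$. Its centre is within $o(\lambda^{-j(\pi\sigma)})$ of the centre of $J_\gamma$. It contains $J_\gamma$ if $\gamma$ is of type T, and all but $o(m(a))$ of the mass if $\gamma$ is of type R. On this interval, $w=\kappa\lambda^{j(\sigma)}(1+O(E))$. By Lemma \ref{bounds}, only a fraction $o(1)$ of the created $g$ collides again. \cqfd

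The next lemma produces the mirrors of round $n+1$. Its point is that an error $E$ in the inflows gives only an error $O(E^2)$ in the shape of the outflow.

\begin{lemma}\label{place}
For each strip $\alpha$ of family $i$ and round $n+1$, let $\gamma=S(\key\alpha,\pi^2\sigma_\alpha)$, and assume that on $J_\alpha\times J_\gamma$
\begin{align}\label{input}
u^{in}=\frac{m(a)}{|J_\gamma|}(1+e_1(a,c)),\qquad e_1=O(E),\qquad\int_{J_\gamma}e_1\,dc=0.
\end{align}
Assume that $m(a)\leq2r_\alpha$ if $\alpha$ is thin, and that $m(a)=Ar_\alpha/\kappa$ if it is of type T. Then $g^{out}\leq3A\lambda^{j(\sigma_\alpha)}$ for $a\in J_\alpha$. If $\alpha$ is thin,
\begin{align}\label{output}
g^{out}(a,d)=m(a)\,\kappa\lambda^{j(\pi\sigma_\alpha)}(1+O(E^2)),\qquad d\in J_{P(\alpha)}.
\end{align}
If $\alpha$ is of type T, then $g^{out}$ satisfies the lower bounds in (H2) for round $n+1$.
\end{lemma}
\underline{Proof of Lemma \ref{place}.}\\
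Put $\sigma=\pi\sigma_\alpha$ and $j=j(\sigma)$. In round $n$, the strip $\alpha$ is a client of at most $N$ strips, all of type P or K and of stage $\sigma$. Their windows have the $c$-interval $J_\gamma$, and there $w\leq2\kappa\lambda^j$. So $g^{out}\leq2\kappa\lambda^jm(a)$, which gives the upper bound. Also, at most a fraction $2N\kappa=2E^2$ of the mass $m(a)$ collides. Hence $u$ differs from $u^{in}$ by $O(E^2)m(a)$ in $L^1(J_\gamma)$.

Let $\delta$ be $P(\alpha)$ or $K(\alpha)$, and $d\in J_\delta$. The $c$-interval on which $b\in J_{P(\delta)}$ is a translate of $J_\gamma$ by $o(|J_\gamma|)$. The errors $e_1$ in \eqref{input} and $e$ in (H2) have mean zero on these two intervals. So, up to $o(1)$, only their product contributes. With \eqref{wbound} this gives
\begin{align}\label{source}
\int_{J_\gamma}uw\,dc=m(a)\,\kappa\lambda^j(1+O(E^2)).
\end{align}

It remains to account for the losses by $h$. Consider an $h$-line on the same track, with $c\in J_\gamma$, issued from $(\alpha_1,\delta_1)$. By Lemma \ref{tracks}(d), $\delta_1$ has the stage, type and aim of $\delta$. By Lemma \ref{tracks}(b),(c), the pair $(\alpha_1,\delta_1)$ is then proper, and $\alpha_1$ has the same stage and aim as $\alpha$.

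If $\alpha$ is thin, there are at most $N$ such $\alpha_1$, and all are thin. Each contributes at most $|J_{\alpha_1}|\cdot2r_{\alpha_1}\cdot2\kappa\lambda^j=4\kappa$ to $\int h\,dc$. So the loss is a fraction $O(E^2)$, and \eqref{output} follows from \eqref{source}.

If $\alpha$ is of type T, then $\alpha_1=\alpha$. Fix one of the tracks $\ell$ occurring in (H2) for $\alpha$. Then $a+\ell\in J_\delta$ for all $a\in J_\alpha$. On this track, in the variables $(a,c)\in J_\alpha\times J_\gamma$,
\begin{align*}
\partial_cg=\partial_ah=uw-gh,
\end{align*}
and $g$ and $h$ vanish on their respective ingoing sides. The function $\Psi(a)=\int_{J_\gamma}h\,dc$ therefore satisfies
\begin{align*}
\Psi'(a)=g^{out}(a,a+\ell)\geq e^{-\Psi(a)}\int_{J_\gamma}uw\,dc.
\end{align*}
(Passing to $e^\Psi$ is the substitution of Thomas \cite{Th}.) By \eqref{source},
\begin{align*}
\exp\int_{J_\alpha}g^{out}(a,a+\ell)\,da\geq1+\iint uw\,da\,dc\geq\frac A{20}=e^\Theta.
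\end{align*}
\cqfd

\section{Choice of the initial value.}\label{initial}
The collisions are linked by using $g^{out}$ of round $n$ as the inflow of round $n+1$: as $u^{in}$ on test pairs, and as $w^{in}$ on mirror pairs. Lemma \ref{survival} shows that a fixed fraction of the mass on every plane reaches its destination, however many rounds this takes. Lemma \ref{tuning} adjusts the initial masses, and Lemma \ref{glue} assembles the solution.

The inflows of round $1$ are chosen as follows. On each proper mirror pair $(\delta,\beta)$, put $w^{in}=\kappa\lambda^{j(\sigma_\delta)}$ if $\delta$ is thin, and $w^{in}=A\lambda^{j(\sigma_\delta)}$ if it is of type T. For each strip $\alpha$ of round at least $2$, with $\gamma=S(\key\alpha,(0,0))$, put
\begin{align*}
u^{in}(a,c)=\mu(a)/|J_\gamma|\quad\text{on }J_\alpha\times J_\gamma,\qquad0\leq\mu(a)\leq Mr_\alpha.
\end{align*}
Elsewhere the inflows vanish. Then (H1) and (H2) hold in round $1$. There is one Borel function $\mu$ for each family, still to be chosen.

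On a fixed plane $a$, the equations for $u$ and $g$ are linear, with bounded coefficients $w$ and $h$. They are the forward equations of a \emph{tagged particle}. It starts uniformly distributed in $J_\gamma$, and jumps from $u$ to $g$ at rate $w$, and back at rate $h$. If it leaves a collision in the state $g$ with $d\in J_\delta$, we say that it is \emph{in} $\delta$, and it enters the next round. Otherwise it is discarded. The densities on the plane are $\mu(a)$ times its law.

\begin{lemma}\label{survival}
Let $\alpha$ be a strip of round $n+1\geq2$, and assume (H2) in the rounds $1,\dots,n$. For $a\in J_\alpha$, let $\phi_1(a)$ be the probability that the particle is in $S(\key\alpha,\pi^2\sigma_\alpha)$ after round $n-1$. Then
\begin{align*}
\phi_1(a)\geq c_1:=\tfrac14e^{-4A}(\kappa/2)^{10},
\end{align*}
and \eqref{input} holds in round $n$ with $m(a)=\mu(a)\phi_1(a)$.
\end{lemma}
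\underline{Proof of Lemma \ref{survival}.}\\
Put $k=k_\alpha$. Let $\rho\preceq\pi^3\sigma_\alpha$ be the stage with $j(\pi\rho)<k<j(\rho)$. Along the ancestors of $\sigma_\alpha$, the strips $S(\key\alpha,\cdot)$ are of type T up to $\rho$, and of type R afterwards. There are at most $10$ of the latter. By Lemma \ref{relay}, each of them receives at least a fraction $\kappa/2$ of the mass in the preceding one, in the form \eqref{input}. This proves the lemma if $\rho$ has round at most $0$. Otherwise it remains to show that the particle is in $S(\key\alpha,\rho)$ with probability at least $\frac14e^{-4A}$.

\head{Step I. One round.}
Say that the particle is in lane $\nu$ if it is in a strip of type T in that lane. Let it be in lane $\nu$ after round $l-1$, where $l$ is at most the round of $\rho$. By Lemma \ref{region}, in round $l$ it can collide only in the strips $S(\key\alpha,\sigma)$ of type T and round $l$. By Lemma \ref{strips}(b), it passes them in the order of increasing lane.

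It enters through the first window if $\pi\sigma$ is its present stage. It enters through the second window if $\sigma$ is mature and lies in a lane larger than $\nu$. Indeed, the gap of $13$ between the lanes puts its coordinate $c$ within $o(\lambda^{-j(\pi\sigma)})$ of the centre of $J^0$. This remains true for the later mature strips if the particle has jumped to $g$ and back in an earlier strip. In both cases its track is one of those in (H2). Call such a passage a \emph{trial}.

By Lemma \ref{bounds}, whatever happened before, a trial \emph{succeeds}, meaning that the particle leaves the collision in that strip, with probability at least $1-\epsilon$. Also, the particle passes a strip without any jump with probability at least $e^{-4A}$.

\head{Step II. An intermediate stage.}
Let $\nu_0$ be the lane of $\rho$. If $\nu_0=0$, or if $k>j(100\nu_0,\nu_0-1)+30$, put $\rho_1=\rho$. Otherwise put $\rho_1=(100\nu_0,\nu_0-1)$. In the second case, $\rho$ comes at most $31$ steps after $\rho_1$. A particle in $S(\key\alpha,\rho_1)$ then reaches $S(\key\alpha,\rho)$ if it passes the strip of lane $\nu_0-1$ without a jump, and succeeds in at most $31$ trials. This has probability at least $\frac12e^{-4A}$. So it is enough to prove that the particle is in $S(\key\alpha,\rho_1)$ with probability at least $\frac12$.

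Write $\rho_1=(n_1,\nu_1)$. For $0\leq\nu\leq\nu_1$, let $\bar f_\nu$ be the last $l$ with $j(l-1,\nu)<k$, and put
\begin{align*}
f_\nu=\min(\bar f_\nu,200(\nu+1)),\qquad f_{-1}=0.
\end{align*}
Thus $f_\nu$ is the last round in which lane $\nu$ is open to the particle. If $\nu_1\geq1$, then in both cases $j(100\nu_1+13,\nu_1-1)<k<j(n_1-1,\nu_1-1)$. The formula for the depths now gives
\begin{align}
&f_{\nu_1-1}<n_1\leq f_{\nu_1},\qquad0<f_\nu-f_{\nu-1}\leq200\quad(0\leq\nu\leq\nu_1),\label{f1}\\
&\bar f_{\nu-1}\geq100\nu+14+80(\nu_1-\nu)\quad(1\leq\nu\leq\nu_1).\label{f2}
\end{align}
In particular, lane $\nu$ is mature in round $f_{\nu-1}+1$, for $1\leq\nu\leq\nu_1$.

\head{Step III. Counting the failures.}
In a round $l\leq n_1$, a particle in lane $\nu$ has its first trial in lane $\nu$ if $l\leq f_\nu$. If $l=f_\nu+1$, it is \emph{forced} into lane $\nu+1$, and has its first trial there. After a failure in lane $\nu'$, it has a new trial in lane $\nu'+1$ in the same round, provided that this lane is mature.

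Call a failure in lane $\nu'$ \emph{fatal} if $\nu'=\nu_1$, or if lane $\nu'+1$ is not yet mature. If no fatal failure occurs up to round $n_1$, then by \eqref{f1} the particle ends in $S(\key\alpha,\rho_1)$.

Suppose that a fatal failure occurs, the first one being in lane $\nu'$. Let $\nu$ be the last lane into which the particle was forced before, with $\nu=0$ if there is none. Put $s=\nu'-\nu+1$. Then the particle has failed $s$ times in the rounds $f_{\nu-1}<l\leq f_{\nu'}$. By \eqref{f1}, these failures are among the first $201s$ trials from round $f_{\nu-1}+1$ on. For given $\nu$ and $s$, this has probability at most $2^{201s}\epsilon^s=16^{-s}$.

Moreover, either $\nu'=\nu_1$, or $f_{\nu-1}+1<100(\nu+s)+15$. By \eqref{f2} and the definition of $f_{\nu-1}$, it follows that $\nu\leq s$ or $\nu_1-\nu<2s$. For given $s$, this leaves at most $3s+1$ values of $\nu$. The probability of a fatal failure is therefore at most
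\begin{align*}
\sum_{s\geq1}(3s+1)16^{-s}<\tfrac12.
\end{align*}
\cqfd

The constant $c_1$ depends neither on $M$ nor on $\lambda$. Take
\begin{align}\label{M}
M=\frac A{\kappa c_1}.
\end{align}

\begin{lemma}\label{tuning}
The functions $\mu$ can be chosen so that (H1) and (H2) hold in every round.
\end{lemma}
\underline{Proof of Lemma \ref{tuning}.}\\
In a collision, the coordinate $a$ is non-decreasing along all characteristics. So the solution in $\{a\leq a_0\}$ does not depend on $u^{in}$ in $\{a>a_0\}$. By Lemma \ref{strips}(b) and induction, the mirrors of the rounds up to $n$ do not depend on the values of $\mu$ on strips of later rounds.

Suppose that $\mu$ has been chosen on the strips of the rounds up to $n$, so that (H2) holds in these rounds. By Lemma \ref{bounds}, the collisions of these rounds exist and are uniformly bounded, for all choices $0\leq\mu\leq Mr_\alpha$ on the remaining strips.

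Let $\alpha$ have round $n+1$, and let $a\in J_\alpha$. Let $\phi_2(a)$ be the probability that the particle is in $P(\alpha)$ after round $n$. We impose
\begin{align}
&\mu(a)=r_\alpha\min\Big\{M,\ \frac2{\phi_1(a)},\ \frac\kappa{\phi_2(a)}\Big\}&&\text{if $\alpha$ is thin},\label{mu1}\\
&\mu(a)=r_\alpha\min\Big\{M,\ \frac A{\kappa\phi_1(a)}\Big\}&&\text{if $\alpha$ is of type T}.\label{mu2}
\end{align}
The right-hand sides are Lipschitz functions of $(\phi_1,\phi_2)\in[0,1]^2$. Apart from the values already chosen, $\phi_1(a)$ and $\phi_2(a)$ depend only on $\mu(a')$ for $a'\leq a$ in the same family. So these are equations of Volterra type, and we solve them from left to right.

Let $\mu$ and $\tilde\mu$ agree to the left of an interval $I$ of length $\tau$. In each of the first $n$ rounds, Gronwall's lemma bounds the difference of the two solutions in $\{a\in I\}$ by $C'\sup_I|\mu-\tilde\mu|$. Here $C'$ may depend on $n$ and $\lambda$, but not on $I$. The differences of $w$ and of $h$ vanish at the left end of $I$, and their lines cross $\{a\in I\}$ in time $\tau$. So these two differences are at most $C'\tau\sup_I|\mu-\tilde\mu|$, with a new $C'$. The same is then true of the differences of $\phi_1$ and $\phi_2$, since $w$ and $h$ are the jump rates. For small $\tau$, \eqref{mu1}--\eqref{mu2} is thus a contraction on the bounded Borel functions on $I$. Finitely many such steps cover the strips of round $n+1$.

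By Lemma \ref{survival} and \eqref{M}, the entry $M$ can be dropped from both minima. So the hypotheses of Lemma \ref{place} hold. This gives the upper bound in (H2), and the assertions for type T.

For thin $\alpha$, \eqref{output} shows that $\phi_2=\kappa\phi_1(1+O(E^2))$. Hence the last entry in \eqref{mu1} is the smallest one. Then the mass in $J_{P(\alpha)}$ is exactly $\kappa r_\alpha$ on every plane $a$, and $m(a)=r_\alpha(1+O(E^2))$. By \eqref{output} again,
\begin{align*}
g^{out}=\kappa\lambda^{j(\sigma_\alpha)}(1+e)\quad\text{on }J_\alpha\times J_{P(\alpha)},\qquad e=O(E^2),\qquad\int_{J_{P(\alpha)}}e\,dd=0.
\end{align*}
For $E$ small enough, $|e|\leq E$. This is (H2) in round $n+1$. \cqfd

\begin{lemma}\label{glue}
The collisions of all rounds fit together into a solution of \eqref{broadwell} for $-2\leq t<0$.
\end{lemma}
\underline{Proof of Lemma \ref{glue}.}\\
The set $\cR$ of the collision $(n,i)$ lies within $O(\lambda^{-n-1})$ of the point
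\begin{align*}
a=0,\qquad c=-e_{n-1}^c,\qquad d=-e_n^d.
\end{align*}
Thus round $n$ takes place at time $-\lambda^{1-n}(1+o(1))$, with one collision in each quadrant of the $(x,y)$-plane. Start with the inflows of round $1$, and let all densities move freely from one collision to the next. The resulting function $F$ involves finitely many rounds before any negative time. It solves \eqref{broadwell}, provided that opposite beams meet only when they belong to the same collision.

Consider the beams parallel to the $x$-axis, the other case being symmetric. They are the beams $g,h$ of the odd rounds $n-1$ and the beams $u,w$ of the even rounds $n$. They lie in the two bands $y=\pm\lambda^{1-n}(1+o(1))$, and different values of $n$ give disjoint bands.

One band contains two collisions of round $n-1$, at $x=\pm\lambda^{2-n}(1+o(1))$. Each of them sends $g$ towards $x=0$, and $h$ away from it. So opposite beams from different collisions of round $n-1$ can meet only if they are the two beams $g$, or their continuations.

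Each beam $g$ consists of the $u^{in}$ of one of the two collisions of round $n$ in the band, and the $w^{in}$ of the other. The tracks of these two collisions lie within $O(\lambda^{-n-1})$ of $-e_{n-1}^c$ and $-e_{n-1}^b$, respectively, and these two values differ by $\frac12\lambda^{-n}$. So they do not interfere. The last remark also covers the inflows of round $1$. \cqfd

\noindent\underline{Proof of Theorem \ref{main}.}\\
Let $f^0=F(-2,\cdot)$. It consists of the inflows of round $1$, so it is non-negative, bounded and compactly supported. The solution $F$ is bounded on $[-2,t]\times\R^2$ for every $t<0$. For negative times, the collisions of round $n$ change it only within a distance $C\lambda^{1-n}$ of the origin. Hence it is bounded outside any neighbourhood of the origin.

Every round $n\geq2$ has a strip $\delta$ of type T. By (H2) and \eqref{depths}, its mirror has $w^{in}\geq\lambda^{j(\sigma_\delta)}\geq\lambda^{8n/5}$ on a set of lines of positive measure. This beam is present at all times $t\geq-\frac12\lambda^{2-n}$, and by \eqref{wbound} it keeps at least half its density. Choosing $n$ with $\frac12\lambda^{1-n}\leq|t|\leq\frac12\lambda^{2-n}$ gives $\|F(t)\|_{L^\infty}\geq c|t|^{-8/5}$ for $-\frac12\leq t<0$. After decreasing $c$, this holds for $-2\leq t<0$. A shift of time completes the proof, with $t_*=2$. \cqfd

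\noindent\underline{Proof of Corollary \ref{cor}.}\\
(a) Replace $F$ by $\Lambda F(\Lambda t,\Lambda x,\Lambda y)$, and let $\Lambda\to\infty$.

(b) Mollify $f^0$. Suppose that, along a sequence of mollifications, the solutions were bounded by one constant on $[0,t_*[$. By Gronwall's lemma in $L^1$, they would converge to $F(t)$ for each $t<t_*$. Then $F$ would be bounded.

(c) Regard $t$ as a third space variable, and take the box $]0,t_*+1[\,\times\,]-R,R[^2$ with $R$ large. Prescribe $f^0$ on the face $t=0$, and zero on the other ingoing parts of the boundary. By Gronwall's lemma, a bounded solution would coincide with $F$ for $t<t_*$, which is impossible. \cqfd

\end{document}
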